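\documentclass[11pt,letterpaper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\Fq}{\mathbb{F}_q}
\newcommand{\Fpbar}{\overline{\mathbb{F}}_p}
\newcommand{\AG}{\mathrm{AG}}
\newcommand{\PG}{\mathrm{PG}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\AAA}{\mathbb{A}}
\newcommand{\QQ}{\mathcal{Q}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\Inc}{\mathcal{I}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
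\newcommand{\II}{\mathrm{II}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\mult}{mult}

\title[Ovoids in large characteristic]{The classification of ovoids of $Q(4,q)$ in large characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 51E20; Secondary 51E12, 11T06, 14G15}
\keywords{Ovoids, directions, cylinder conjecture, symplectic spreads, log canonical threshold}

\begin{document}

\begin{abstract}
The ovoids of the parabolic quadric $Q(4,q)$ correspond to the sets of
$q^2$ points in $\AG(3,q)$ which determine no direction on a conic.
For $q$ prime these sets are planes, while over other fields there are
further examples. We prove that, for every $h$ and every sufficiently
large prime $p$, each ovoid of $Q(4,p^h)$ is an elliptic quadric or a
Kantor ovoid. No hypothesis is made on its degree or its automorphisms.
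The proof first shows that any nonempty subset of $\Fp^N$ can be cut
down, by a polynomial of degree at most $\eps p$, to a positive
proportion of a variety of bounded degree. Together with the known
congruence for hyperplane sections, this forces an ovoid to be algebraic
of bounded degree over the prime field. The varieties which arise are
then determined from the lines of the quadric tangent to them.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Let $q=p^h$ with $p$ an odd prime, and let $\QQ=Q(4,q)$ be the quadric
$X_0X_4=X_2^2-X_1X_3$ of $\PG(4,q)$. An \emph{ovoid} is a set of points
of $\QQ$ meeting every line of $\QQ$ exactly once; it has $q^2+1$
points. We may assume that it contains $P_\infty=(0:0:0:0:1)$. Its other
points then have the form $(1:x:y:z:\kappa)$, where $\kappa=y^2-xz$.
Two such points lie on a line of $\QQ$ exactly when $\kappa$ vanishes on
their difference. Thus the ovoids through $P_\infty$ are the sets of
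$q^2$ points of $\AG(3,q)$ which determine none of the $q+1$ directions
on the conic $\kappa=0$. Each of them is a graph $z=f(x,y)$.
Examples are
\begin{equation}\label{eq:kantor}
 z=\vartheta x^{p^s},\qquad
 \vartheta\in\Fq\text{ a non-square},\quad 0\le s<h .
\end{equation}
These are the elliptic quadrics for $s=0$ and, up to collineations, the
\emph{Kantor ovoids} \cite{Kantor} for $s>0$. All other known ovoids of
odd order have $p=3$; see \cite{PW}.

\begin{theorem}\label{thm:main}
For every $h\ge1$ there is $p_0(h)$ such that, for every prime
$p\ge p_0(h)$, each ovoid of $Q(4,p^h)$ is an elliptic quadric or a
Kantor ovoid.
\end{theorem}

By the Klein correspondence, every symplectic spread of $\PG(3,p^h)$
with $p\ge p_0(h)$ is therefore regular or a Kantor semifield spread.
The proof does not give an explicit value of $p_0(h)$. Its first step
is a statement about arbitrary point sets.

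\begin{theorem}\label{thm:local}
For every $N\ge1$ and $\eps>0$ there is $C$ with the following property.
Let $p>C$ be prime and let $T\subseteq\Fp^N$ be nonempty. Then there are
a polynomial $\Delta$ over $\Fpbar$ of degree at most $\eps p$ and a
geometrically irreducible $\Fp$-variety $X\subseteq\AAA^N$ of degree at
most $C$ such that $T'=\{s\in T:\Delta(s)\ne0\}$ satisfies
\[
 T'\subseteq X,\qquad |T'|\ge p^{\dim X}/C .
\]
\end{theorem}

We apply this to an ovoid, regarded as a set of points over the prime
field. Polynomials of sufficiently low degree sum to zero on its affine
part, so none of them is nonzero at exactly one point. We construct such
a polynomial whenever $\dim X<2h$. Hence the ovoid lies on boundedly many
varieties of dimension $2h$ and bounded degree. Their tangent spaces turn
out to be ovoids themselves, and so have the form \eqref{eq:kantor}.
If a general tangent line of one of these varieties had contact of order
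exactly two, the Chebotarev theorem would produce lines of $\QQ$ missing
the ovoid. This gives a differential equation. It has three families of
solutions, and a final counting argument removes the third.

Ball \cite{Ball04} proved that an ovoid of $Q(4,q)$ meets every
hyperplane in $1\bmod p$ points. From this, Ball, Govaerts and Storme
\cite{BGS} deduced that the ovoids of $Q(4,p)$ are elliptic quadrics,
which is the case $h=1$ of Theorem~\ref{thm:main}, for every prime.
The congruence was extended to arbitrary sets of non-determined
directions in \cite{BL,Ball08}, and led to Ball's cylinder conjectures
in $\AG(3,p)$. Bartoli and Giannoni \cite{BG} proved the weak conjecture
for polynomial graphs of bounded degree. Proofs of the strong conjecture
for all primes have since been given by Deng, Li and Zhang \cite{DLZ}
and by Sziklai \cite{Sziklai}. These results concern prime fields.

For $h>1$, the closest earlier results impose a further hypothesis.
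Bartoli and Durante \cite{BD} classify the ovoids for which $\deg f$ is
less than a constant multiple of $q^{3/13}$. Ball, Blokhuis and Lavrauw
\cite{BBL} classify semifield flocks, and hence the ovoids with $f$
additive, when $p\ge4h^2-8h+2$. We use their theorem for the tangent
spaces. As in \cite{BD,BG}, our argument eventually counts points on
varieties of bounded degree. The difference is that here the bound on
the degree is a conclusion.

Several of the methods come from other areas. The auxiliary polynomial
in Lemma~\ref{lem:degree} is of the kind used by Stepanov and by St\"ohr
and Voloch \cite{SV}. The degree bound for Frobenius roots is taken from
\cite{BMS}. Isolating a point by means of a minimal log canonical centre
is a technique from work on Fujita's conjecture \cite{Kawamata}.
Section~\ref{sec:corr} rests on Tao's algebraic regularity lemma
\cite{Tao}, and the use of Frobenius and inertia elements follows the
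theory of exceptional covers \cite{FGS}.

Section~\ref{sec:degree} proves Theorem~\ref{thm:local}, and
Section~\ref{sec:corr} gives two lemmas on algebraic correspondences.
Section~\ref{sec:components} shows that ovoids are algebraic.
Sections~\ref{sec:tangent} and~\ref{sec:rigid} derive and solve the
differential equation, and Section~\ref{sec:proof} completes the proof
of Theorem~\ref{thm:main}.

\medskip\noindent\textbf{Conventions.}
Two points of a quadric are \emph{collinear} if they lie on a line of
the quadric. We write $\langle\ ,\ \rangle$ for its bilinear form and
$\perp$ for its polarity. A vector or covector is \emph{isotropic} if it
is a zero of $\kappa$ or of the dual form, respectively. A property holds
at a \emph{general} point if it holds on a Zariski dense open set.

\section{Reduction to bounded degree}\label{sec:degree}

Let $R=\Fpbar[w_1,\ldots,w_N]$. Write $I(T)$ for the ideal of a set $T$
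and $\fm_s$ for the ideal of a point $s$. If $n$ is a power of $p$, let
$\fa^{[n]}$ be the ideal generated by the $n$-th powers of the elements
of $\fa$. Every $f\in R$ has a unique expansion
\begin{equation}\label{eq:roots}
 f=\sum_{\alpha\in\{0,\ldots,n-1\}^N}w^\alpha f_\alpha^{\,n},
 \qquad \deg f_\alpha\le\frac{\deg f}{n},
\end{equation}
and $f\in\fa^{[n]}$ if and only if every $f_\alpha$ lies in $\fa$.
The expansion and this criterion extend to the localisations of $R$.

\begin{lemma}\label{lem:component}
Let $T$ be a finite nonempty set, and let $\fa\subseteq I(T)$ be
generated in degrees at most $j$. Let $\fb$ be generated by the elements
of $I(T)$ of degree at most $Nj$. There are a minimal prime $\fp$ of
$\fa$ and a polynomial $\Delta\notin I(T)$ of degree at most $Nj$ such
that $\Delta\fp\subseteq\fb$.
\end{lemma}

\begin{proof}
Choose minimal primes of $\fa$, with repetitions, such that
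$\fp_1\cdots\fp_m\subseteq\fa$, and fix generators for each of them.
Put $J=I(T)^{[n]}=\bigcap_{s\in T}\fm_s^{[n]}$. Since
$\fa^{Nn}\subseteq J$, there is a largest $r<Nn$ with
$\fa^r\not\subseteq J$. For some $i$, the ideal
$\fa^r\fp_1\cdots\fp_{i-1}$ is not contained in $J$, while its product
with $\fp:=\fp_i$ is. A suitable product of generators is therefore a
polynomial $f\notin J$ with $f\fp\subseteq J$ and
$\deg f\le Nnj+O(1)$, the constant being independent of $n$.

Take $n$ large, and choose $\Delta=f_\alpha\notin I(T)$.
By \eqref{eq:roots}, $\deg\Delta\le Nj$. If $g$ is one of the generators
of $\fp$, then every $(gf)_\beta$ lies in $I(T)$ and has degree at most
$Nj$. Hence $gf\in\fb^{[n]}$, so $g^nf\in\fb^{[n]}$, and
$g\Delta=(g^nf)_\alpha\in\fb$.
\end{proof}

\begin{lemma}\label{lem:degree}
For every $N$ and $\eta>0$ there are $\delta>0$ and $C$ with the
following property. Let $p>C$, and let $X\subseteq\AAA^N$ be a
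geometrically irreducible $\Fp$-variety whose ideal is generated, on a
dense open subset of $X$, by polynomials of degree at most $\delta p$.
Suppose that every polynomial of degree at most $\eta p$ vanishing on
$X(\Fp)$ vanishes on $X$. Then $\deg X\le C$.
\end{lemma}

\begin{proof}
We may assume that $k=\dim X$ satisfies $0<k<N$. Put $\fp=I(X)$.
Choose $f_1,\ldots,f_{N-k}\in\fp$, defined over $\Fp$ and of degree at
most $\delta p$, with a maximal Jacobian minor $D\notin\fp$. After
renumbering, $w_1,\ldots,w_k$ are local coordinates on $X$ wherever
$D\ne0$; let $\partial_1,\ldots,\partial_k$ be the associated
derivations. The $f_i$ form a regular system of parameters of $R_\fp$.
Thus $\Phi=\prod f_i$ satisfies
\begin{equation}\label{eq:socle}
 \Phi^{n-1}\notin\fp^{[n]}R_\fp,\qquad
 \Phi^{n-1}\fp\subseteq\fp^{[n]}R_\fp .
\end{equation}
Fix an integer $\lambda>2N/\eta$ and an integer $a$ with
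$\binom{a+k+1}{k+1}>(\lambda a)^k$, and put $\mu=\lambda a$.
We show that $\deg X\le a$.

Call an element of $\Fp(X)$ \emph{small} if it is a quotient of
polynomials of degree $O(\delta p)$, with constants depending only on
$N$ and $\eta$. A bounded number of field operations and derivations
$\partial_i$ preserves smallness, by Cramer's rule. We take $\delta$ so
small that all the degrees $O(\delta p)$ below are less than $\eta p/4$.

\emph{Step 1: a small $p$-th power lies in $\Fp$.} Let $A/B$ be such an
element, so that $AB^{p-1}=c^p$ with $c\in\Fp(X)$. Use \eqref{eq:roots}
with $n=p$. Choose $\alpha$ with $B'=(\Phi^{p-1})_\alpha\notin\fp$, and
put $A'=(AB^{p-1}\Phi^{p-1})_\alpha$. Both have degree $O(\delta p)$,
and \eqref{eq:socle} gives $A'=cB'$ on $X$. Hence
$A'^p=AB^{p-1}B'^p$ on $X$. It follows that $B(A'-AB')$ vanishes on
$X(\Fp)$, and therefore on $X$. Thus $c=A$, that is, $(A/B)^p=A/B$.

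\emph{Step 2: an auxiliary polynomial.} Suppose that $\deg X>a$.
A general linear projection maps $X$ onto a hypersurface of degree
$\deg X$ in $\AAA^{k+1}$. So there are $\mu^k+1$ monomials $e_j$ of
degree at most $a$ which are linearly independent on $X$. The system
\[
 \sum_j c_j\,\partial^\gamma e_j=0\qquad(|\gamma|<\mu)
\]
has at most $\mu^k$ equations. It therefore has a nonzero solution on
$X$ in polynomials $c_j$ over $\Fp$ of degree $O(\delta p)$. Put
$G=\sum c_je_j^{\,p}$.

We claim that $G\notin\fp$. Otherwise divide the relation
$\sum c_je_j^{\,p}=0$ by a nonzero coefficient. Applying a derivation
$\partial_i$ gives a shorter relation with small coefficients. Repeating
this, we reach a nontrivial relation whose coefficients are killed by all
the $\partial_i$. They are $p$-th powers, so they lie in $\Fp$ by
Step~1. This contradicts the independence of the $e_j$.

Let $s\in X(\Fp)$ with $D(s)\ne0$. Since $\mu<p$, Taylor's formula in
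the local ring of $X$ at $s$ gives
\[
 e_j^{\,p}\equiv e_j(s)\equiv
 \sum_{|\gamma|<\mu}\frac{\partial^\gamma e_j}{\gamma!}\,(s-w)^\gamma
 \pmod{\fm_s^\mu}.
\]
Hence $G|_X$ vanishes to order at least $\mu$ at $s$.

\emph{Step 3: lowering the degree.} Put
$f=\Phi^{n-1}G^{\lceil kn/\mu\rceil}$. At each point $s$ as above, the
second factor lies locally in $\fm_s^{[n]}+(f_1,\ldots,f_{N-k})$, so
$f\in\fm_s^{[n]}$. On the other hand $f\notin\fp^{[n]}$ by
\eqref{eq:socle}. For some $\alpha$, therefore, $Df_\alpha$ vanishes on
$X(\Fp)$ but not on $X$. For large $n$ its degree is at most
$kp/\lambda+O(\delta p)<\eta p$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
Put $\eps_{N+1}=\eps$. For $i=N,\ldots,0$ put
$\eta_i=\eps_{i+1}/(N+1)$, and choose $0<\eps_i\le\eta_i$ no larger than
the number $\delta$ which Lemma~\ref{lem:degree} associates with
$\eta_i$. We construct irreducible varieties $X_i$ of codimension at
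least $i$ and polynomials $\Delta_i$ of degree at most $\eps_ip$ with
two properties. The set $T_i=\{s\in T:\Delta_i(s)\ne0\}$ is nonempty and
lies on $X_i$. The ideal $\Delta_iI(X_i)$ is contained in the ideal
$\fb_i$ generated by the elements of $I(T_i)$ of degree at most
$\eps_ip$. Start with $X_0=\AAA^N$ and $\Delta_0=1$.

Let $\fa$ be generated by the elements of $I(T_i)$ of degree at most
$\eta_ip$. If $\fa\not\subseteq I(X_i)$, apply
Lemma~\ref{lem:component} to $T_i$ and $\fa$. Let $X_{i+1}$ be the zero
set of $\fp$, and put $\Delta_{i+1}=\Delta_i\Delta$. Both properties are
preserved. Since $\Delta_iI(X_i)\subseteq\fa\subseteq\fp$ and $\Delta_i$
is nonzero on $T_{i+1}\subseteq X_{i+1}$, we have
$X_{i+1}\subsetneq X_i$.

Thus $\fa\subseteq I(X_i)$ at some stage $i\le N$. Then $\fb_i$ defines
$X_i$ wherever $\Delta_i\ne0$. This ideal is defined over $\Fp$, and
$X_i$ is its only component through a point of $T_i$, so $X_i$ is defined
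over $\Fp$. Lemma~\ref{lem:degree} bounds $\deg X_i$. Finally, the
polynomial functions of degree at most $\eta_ip$ on $X_i$ restrict
injectively to $T_i$. Hence $|T_i|\ge(\eta_ip)^k/k!$, where
$k=\dim X_i$.
\end{proof}

The next lemma turns a local condition into a polynomial which isolates
one rational point.

\begin{lemma}\label{lem:isolate}
Let $X\subseteq\AAA^N$ be irreducible of dimension $k$, let
$T\subseteq X(\Fp)$, and let $f_1,\ldots,f_{N-k}\in I(X)$ have
independent differentials at every point of $T$. Let $g(u,w)$ be a
polynomial in $2N$ variables. Suppose that, in the local rings of $X$,
\[
 g(s,w)\,\fm_s\subseteq\fm_s^{[p]}\ \text{ for all }s\in T,\qquad
 g(s_0,w)\notin\fm_{s_0}^{[p]}\ \text{ for some }s_0\in T .
\]
Then there is a polynomial $H(u)$ which is nonzero at $s_0$ and zero on
the rest of $T$. It is a combination of the coefficients of $g$, regarded
as a polynomial in $w$, with multipliers of degree at most
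$(\deg_wg)/p+\sum\deg f_i$.
\end{lemma}

\begin{proof}
Put $\Gamma=g(u,w)\prod f_i(w)^{p-1}$. The $f_i$ are part of a regular
system of parameters at each $s\in T$. Hence $\Gamma(s,w)$ lies in the
socle of $R/\fm_s^{[p]}$, and is nonzero there for $s=s_0$. That is,
\[
 \Gamma(s,w)\equiv c(s)\prod_{i=1}^N(w_i-s_i)^{p-1}
 \pmod{\fm_s^{[p]}},\qquad c(s_0)\ne0 .
\]
Let $\chi(w)=\prod_i\bigl(1-(w_i-s_{0,i})^{p-1}\bigr)$, and write
\[
 \chi\Gamma=\sum_{\alpha\in\{0,\ldots,p-1\}^N}
 w^\alpha\,\Gamma_\alpha(u;w_1^p,\ldots,w_N^p).
\]
Put $H(u)=\Gamma_{(p-1,\ldots,p-1)}(u;u)$. As
$w_i^p\equiv s_i\pmod{\fm_s^{[p]}}$, comparison of the coefficients of
$(w_1\cdots w_N)^{p-1}$ gives $H(s)=\chi(s)c(s)$ for $s\in T$. Since
$\deg\chi=N(p-1)$, the degree of $\Gamma_{(p-1,\ldots,p-1)}$ in its last
$N$ variables is at most $(\deg_w\Gamma)/p$.
\end{proof}

\section{Correspondences and large sets}\label{sec:corr}

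Fix a nonprincipal ultrafilter on the primes, and let $F$ be the
ultraproduct of the fields $\Fp$. It has characteristic zero, and its
algebraic closure $\overline F$ is isomorphic to $\mathbb C$. The maps
$x\mapsto x^p$ induce an automorphism of $\overline F$ over $F$, which we
call \emph{Frobenius}. Varieties over $F$ correspond to sequences of
$\Fp$-varieties of bounded degree in a fixed ambient space. Other sets
and functions are understood to be ultraproducts of finite ones.
Statements about their sizes, and the symbols $O$ and $o$, are taken
along the ultrafilter. \emph{Definable} means definable in the language
of rings with parameters in $F$.

A set $A\subseteq X(F)$ is \emph{large} if $|A|\ge cp^{\dim X}$ for some
real $c>0$, and \emph{negligible} otherwise. ``Almost all'' means all but
a negligible set. We use the following results.

\begin{itemize}
\item[\textup{(W)}] (Lang--Weil \cite{LW}) A variety of dimension $k$
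has $O(p^k)$ rational points, and $(1+o(1))p^k$ if it is geometrically
irreducible. The estimates are uniform in families. Note that the
component of a normal variety through a rational point is geometrically
irreducible.
\item[\textup{(D)}] (Chatzidakis--van den Dries--Macintyre
\cite[Main Theorem and \S2]{CDM}) The nonempty members of a definable
family have size $(\mu+o(1))p^k$, with $(k,\mu)$ in a finite set, and
each pair occurs on a definable set of parameters. Every definable subset
of $X(F)$ is the image of $\widetilde X(F)$ under a morphism
$\widetilde X\to X$ with finite fibres. After removing a proper closed
subset of an irreducible $X$, this morphism may be taken \'etale.
\item[\textup{(R)}] (Tao \cite[Lemma~5]{Tao}) Let $X$ be geometrically
irreducible of dimension $k$, and let $D\subseteq X(F)^2$ be definable.
There is a finite definable partition of $X(F)$ such that
$\sum_{(P,P')\in D}f(P)f'(P')=o(p^{2k})$ whenever $f,f'$ are bounded real
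functions and $f$ has sum zero on each part.
\end{itemize}

\begin{lemma}\label{lem:mixing}
Let $\pi\colon W\to X$ and $\pi'\colon W\to X'$ be dominant morphisms of
geometrically irreducible $F$-varieties. Suppose that every element of
$\overline{F(W)}$ which is algebraic over both $F(X)$ and $F(X')$ lies in
$\overline F$. Then there is a finite definable partition of $X(F)$ such
that
\begin{equation}\label{eq:mixing}
 p^{-\dim W}\sum_{w\in W(F)}f(\pi w)f'(\pi'w)=o(1)
\end{equation}
whenever $f,f'$ are bounded and $f$ has sum zero on each part.
\end{lemma}

\begin{proof}
We may shrink $W$ so that $\pi$ and $\pi'$ are smooth. Put $k=\dim X$,
and give the points of $X(F)$ and $X'(F)$ the weights $p^{-k}$ and
$p^{-\dim X'}$. Write the left side of \eqref{eq:mixing} as an inner
product $(Mf,f')$. The fibre product
$\mathcal W=W\times_{X'}W\times_X\cdots\times_{X'}W$, with $2k+2$
factors, has pure dimension, say $d$. Its points are paths with vertices
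$P_0,\ldots,P_{2k+2}$, lying alternately in $X$ and $X'$, and
\begin{equation}\label{eq:paths}
 \bigl((M^*M)^{k+1}f,f\bigr)
 =p^{-d}\sum_{\mathcal W(F)}f(P_0)f(P_{2k+2}).
\end{equation}

Take the generic point of a component of $\mathcal W$, and let
$Z_i\subseteq X$ be the locus of $P_0$ over $\overline{F(P_i)}$. The
points $P_0$ and $P_{i+1}$ are algebraically independent over $F(P_i)$.
So $Z_i$ is also the locus of $P_0$ over $\overline{F(P_i,P_{i+1})}$, and
$Z_i\subseteq Z_{i+1}$. If equality holds, the field of definition of
$Z_i$ lies in $\overline{F(P_i)}\cap\overline{F(P_{i+1})}=\overline F$,
whence $Z_i=X$. It follows that $Z_{2k+2}=X$. Thus every component of
$\mathcal W$ dominates $X\times X$ through its two end points.

We may therefore discard the paths over a proper closed subset of
$X\times X$, and assume that all fibres have dimension $d-2k$. By
\textup{(D)}, the right side of \eqref{eq:paths} is then, up to $o(1)$,
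a finite linear combination of sums $p^{-2k}\sum_Df(P)f(P')$ with $D$
definable. By \textup{(R)} it is $o(1)$ for a suitable partition. The
spectral theorem and H\"older's inequality give $\|Mf\|=o(1)$.
\end{proof}

The second lemma says that a large set cannot avoid a family of
subvarieties, each of which is normal at the point to which it is
attached.

\begin{lemma}\label{lem:recurrence}
Let $W\to X_1\to X$ be dominant morphisms of geometrically irreducible
$F$-varieties, with composite $\pi$. Suppose that $W\to X_1$ is flat,
has normal geometrically irreducible fibres, and has a section $e$. Let
$\pi'\colon W\to X$ be nonconstant on each of these fibres, with
$\pi'e=\pi e$. If $A\subseteq X(F)$ has large preimage in $X_1(F)$, there
is $w\in W(F)$ such that $\pi w$ and $\pi'w$ are distinct points of $A$.
\end{lemma}

\begin{proof}
We argue by induction on $\dim X$, the case $\dim X=0$ being vacuous.
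Shrink $X_1$ so that it is smooth, and smooth over $X$. Then $W$ is
normal. Note that $\pi'$ is dominant.

Suppose first that the hypothesis of Lemma~\ref{lem:mixing} fails for
some transcendental element $b$. Since $F(W)$ is a regular extension of
$F(X_1)$, the conjugates of $b$ over $F(X_1)$ are also algebraic over
both copies of $F(X)$. Some coefficient $\beta\in F(X_1)$ of its minimal
polynomial is therefore nonconstant and has the same property. For all
but finitely many $c\in F$, neither $\pi$ nor $\pi'$ is dominant on the
level set $\beta=c$. By averaging, we can choose such a $c$ and a
geometrically irreducible component $X_1'$ of $\{\beta=c\}\subset X_1$ in
which the preimage of $A$ is large. The closure $X'$ of its image is a
hypersurface in $X$. Let $W'$ be the part of $W$ over $X_1'$. The closure
of $\pi'(W')$ is irreducible, contains $X'$ and is not $X$, so it equals
$X'$. We conclude by induction.

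Otherwise apply Lemma~\ref{lem:mixing} to both $\pi$ and $\pi'$, and take
a common refinement of the two partitions. In counting the $w$ with
$\pi w,\pi'w\in A$, we may replace the indicator function of $A$ by its
averages on the parts. Choose a part $D$ such that $A\cap D$ has large
preimage in $X_1(F)$. The average on $D$ is bounded away from zero, so
the count is large provided that the set of $w$ with $\pi w,\pi'w\in D$
is large.

By \textup{(D)}, there is an \'etale morphism $\widetilde X\to X$ which
maps $\widetilde X(F)$ into $D$, and there are $x\in\widetilde X(F)$ and
$x_1\in X_1(F)$ with the same image. The variety
$\widetilde X\times_XW\times_X\widetilde X$, formed with $\pi$ and
$\pi'$, is \'etale over $W$, hence normal. It has the rational point
$(x,e(x_1),x)$, so \textup{(W)} gives the required large set. The points
with $\pi w=\pi'w$ lie on a proper subvariety and are negligible.
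\end{proof}

\section{The components of an ovoid}\label{sec:components}

From now on $h$ is fixed. Choose an ovoid of $Q(4,p^h)$ through
$P_\infty$ for each $p$, and let $\OO$ be their ultraproduct. Put
$S=\OO\setminus\{P_\infty\}$. Let $\bQ$ be the Weil restriction of $\QQ$
to $F$, so that $\bQ(F)$ is the point set of $\QQ$. Over $\overline F$,
\[
 \bQ=\prod_{i\in\mathbb Z/h}\QQ_i
\]
is a product of quadrics which Frobenius permutes cyclically. A rational
point $P$ has coordinates $P_i=P^{p^i}$. By means of the coordinates
$(x,y,z,\kappa)$ we regard $S$ as a subset of $\AAA^{4h}(F)$. The $4h$
variables fall into $h$ groups of four, one for each factor.

\begin{lemma}\label{lem:moments}
A polynomial of degree at most $p-2$ in each group of variables has sum
zero on $S$. In particular, it is not nonzero at exactly one point
of $S$.
\end{lemma}

\begin{proof}
Every hyperplane meets $\OO$ in $1\bmod p$ points \cite{Ball04,BGS}.
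Hence $\sum_{P\in\OO}(\xi\cdot P)^{q-1}=0$ for all $\xi\in\Fq^5$. The
degree in $\xi$ is less than $q$, so this is a polynomial identity. Now
expand
\[
 (\xi\cdot P)^{q-1}=\prod_{i=0}^{h-1}(\xi^{p^i}\cdot P_i)^{p-1}.
\]
The resulting monomials in $\xi$ are distinct, and the multinomial
coefficients are nonzero. So every form of degree $p-1$ in each $P_i$ has
sum zero on $\OO$. The homogenisation of the given polynomial is such a
form, and it vanishes at $P_\infty$.
\end{proof}

Let $X$ be a smooth variety in characteristic zero, and let $f\ne0$ be a
function vanishing at $P$. For a prime divisor $E$ on a smooth birational
model over $X$, let $a_E$ be one plus the order of the Jacobian along
$E$. The \emph{log canonical threshold} is
\[
 \lct_P(f)=\min_E\frac{a_E}{\ord_Ef}
 \le\min\Bigl\{1,\frac{\dim X}{\mult_Pf}\Bigr\},
\]
where $E$ runs over the divisors whose closed image contains $P$. The
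closed images of the divisors attaining the minimum are the
\emph{centres} of $f$ at $P$. They lie in $\{f=0\}$. We need two results.

\begin{itemize}
\item[\textup{(M)}] (Kawamata
\cite[Proposition~1.5, Theorem~1.6]{Kawamata}) There is a unique minimal
centre at $P$, and it is normal at $P$. By uniqueness it is defined over
any field over which $X$, $f$ and $P$ are defined.
\item[\textup{(H)}] Let $X$, $f$ and $P$ be defined over $F$. If
$0<c'<\lct_P(f)$, then $f^{\lceil c'p\rceil}\notin\fm_P^{[p]}$
(Hara--Yoshida \cite[Theorem~6.8]{HY}). If $E$ has image $P$, then every
$g\notin\fm_P^{[p]}$ satisfies $\ord_Eg\le(p-1)a_E$
(Hara--Watanabe \cite[Theorem~3.3]{HW}).
\end{itemize}

The assertions in \textup{(H)} concern the reductions modulo $p$. They
hold at all closed points of a dense open subset of the spectrum of a
finitely generated ring of definition, and hence along the ultrafilter.

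For $P\in\bQ$ put $f_P(w)=\prod_i\langle P_i,w_i\rangle$. In the affine
chart the $i$-th factor is $\kappa(w_i-P_i)$, so $\mult_Pf_P\ge2h$. If
$P,P'\in S$ are distinct, then $f_P(P')$ is the norm of a nonzero element
of $\Fq$, and is nonzero.

\begin{lemma}\label{lem:threshold}
Let $0<\eps<1$, let $X\subseteq\AAA^{4h}$ be a geometrically irreducible
$F$-variety, and let $\Delta$ have degree at most $\eps p$. Suppose that
$T=\{s\in S:\Delta(s)\ne0\}$ is a large subset of $X(F)$. Then
$\dim X>0$, and $\lct_P(f_P|_X)\ge1-\eps$ for general $P\in X$.
\end{lemma}

\begin{proof}
Lemma~\ref{lem:moments} gives $|T|>1$. Thus $\dim X>0$ and
$f_P|_X\ne0$ for general $P$. Since $T$ is Zariski dense, $X$ lies in
$\bQ$.

Let $P$ be the generic point of $X$, regarded as a point of $X$ over
$F(X)$. Put $c=\lct_P(f_P|_X)$, and let $Z$ be the minimal centre.
Suppose that $\dim Z>0$. By \textup{(M)}, a neighbourhood of $P$ in $Z$
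spreads out to a family as in Lemma~\ref{lem:recurrence}, with $X_1$ open
in $X$. That lemma gives distinct $s,s'\in T$ with $f_s(s')=0$, which is
impossible. So $Z=\{P\}$, and some divisor $E$ with image $P$ has
$a_E=cm$, where $m=\ord_Ef_P$.

Spread out a log resolution. We obtain a dense open set $X^\circ$ at each
point of which the threshold is $c$ and there is such a divisor, with the
same $m$. We may assume that $X^\circ$ is defined by the nonvanishing of
one polynomial $\Delta'$, and that fixed equations
$f_1,\ldots,f_{4h-\dim X}$ of $X$ have independent differentials on it.
These polynomials have bounded degree. Put $T^\circ=T\cap X^\circ$.

Fix $0<c'<c$ and put $r=\lceil c'p\rceil$. By the first part of
\textup{(H)}, there is a largest $t\ge0$ such that
$f_s^{\,r}\fm_s^t\not\subseteq\fm_s^{[p]}$, in the local ring of $X$, for
some $s\in T^\circ$. The second part gives $rm+t\le(p-1)cm$, so
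$t\le(c-c')mp$. For a suitable monomial $w^\gamma$ of degree $t$, the
polynomial
\[
 g(u,w)=f_u(w)^r\,(w-u)^\gamma
\]
satisfies the hypotheses of Lemma~\ref{lem:isolate} on $T^\circ$. The
resulting polynomial $H$ has degree at most $r+t+O(1)$ in each group of
variables, and $\Delta\Delta'H$ is nonzero at exactly one point of $S$.
Lemma~\ref{lem:moments} forces $\eps+c'+(c-c')m\ge1$. Now let $c'$ tend
to $c$.
\end{proof}

\begin{proposition}\label{prop:algebraic}
The set $S$ is contained in a finite union of geometrically irreducible
closed $F$-subvarieties $Y\subset\bQ$ of dimension $2h$, in each of which
$\OO\cap Y(F)$ is large. For almost all $P\in\OO\cap Y(F)$, the space
$T_PY$ contains no nonzero rational isotropic vector.
\end{proposition}

\begin{proof}
Suppose that finitely many such varieties have been found and do not
cover $S$. Choose a polynomial $G$ of bounded degree which vanishes on
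them but not on $S$. Apply Theorem~\ref{thm:local}, with $\eps=1/(8h)$,
to $\{s\in S:G(s)\ne0\}$. This gives $X$ and $\Delta$, and $\dim X\le2h$
because $|S|=p^{2h}$. Lemma~\ref{lem:threshold}, applied to $G\Delta$,
gives
\[
 1-\frac1{4h}\le\lct_P(f_P|_X)\le\frac{\dim X}{2h}.
\]
Hence $\dim X=2h$, and $X$ contains at least $p^{2h}/C$ new points of
$S$. Here $C$ depends only on $h$, so the process stops after at most $C$
steps.

Let $Y$ be one of the varieties obtained. Apply
Lemma~\ref{lem:threshold} to a polynomial of bounded degree vanishing on
the others but not on $Y$. Now $\eps$ is arbitrary, so
$\lct_P(f_P|_Y)=1$ for general $P$. In particular
$\mult_P(f_P|_Y)=2h$.

Suppose that the second assertion fails. The rational isotropic tangent
directions are covered by finitely many geometrically irreducible
$F$-subvarieties of the projectivised tangent bundle, consisting of
isotropic directions. We may take each to be either smooth over $Y$ or
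not dominant. By \textup{(W)}, applied to the fibres, $\OO$ has large
preimage in one of the smooth ones, say $X_1$.

Let $(P,v)$ be the generic point of $X_1$. Blow up $P$ in $Y$ over the
field $F(X_1)$. Near the point $v$ of the exceptional divisor $\{e=0\}$
we have $f_P=e^{2h}\tilde f$, where $\tilde f(v)=0$ since $v$ is
isotropic. For a divisor $E$ over the blow-up whose image contains $v$,
let $\tilde a_E$ be the analogue of $a_E$. Then
\[
 \tilde a_E=a_E-(2h-1)\ord_Ee\ge\ord_Ef_P-(2h-1)\ord_Ee
 =\ord_E\tilde f+\ord_Ee .
\]
Thus $\lct_v(\tilde f)=1$, and no centre of $\tilde f$ at $v$ lies in the
exceptional divisor. The minimal centre therefore maps nonconstantly into
$\{f_P=0\}$, with $v$ mapping to $P$. Spreading it out over $X_1$ and
applying Lemma~\ref{lem:recurrence}, we again find two collinear points
of $\OO$.
\end{proof}

We call these varieties $Y$ the \emph{components} of $\OO$.

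\section{Tangent lines and ramification}\label{sec:tangent}

The following is the theorem of Ball, Blokhuis and Lavrauw \cite{BBL},
stated through the correspondence between semifield flocks and
translation ovoids \cite{Lunardon}.

\begin{itemize}
\item[\textup{(T)}] Let $p\ge4h^2-8h+2$ be odd. An $\Fp$-subspace of
$\Fq^3$ with $q^2$ elements and no nonzero isotropic vector has the form
\eqref{eq:kantor}, up to a similitude of $\kappa$.
\end{itemize}

Let $Y$ be a component. By Proposition~\ref{prop:algebraic}, \textup{(T)}
applies to $T_PY$ on a Zariski dense set. Extending scalars and
rescaling, we find an $s$ such that, at a general point $P\in Y$,
\[
 T_PY=\{z_i=x_{i+s}\ \text{ for all }i\in\mathbb Z/h\}.
\]
Here $x_i,y_i,z_i$ are linear coordinates on $T_{P_i}\QQ_i$, depending on
$P$, in which the isotropic cone is $y_i^2=x_iz_i$. Call the cosets $I$
of the subgroup generated by $s$ the \emph{cycles} of $Y$, and let $r$ be
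their length. The projection $Y_I$ of $Y$ to $\prod_{i\in I}\QQ_i$ has
dimension $2r$. Hence $Y=\prod_IY_I$, and Frobenius permutes the factors
transitively. When working inside one cycle we index it by
$\mathbb Z/r$, so that
\begin{equation}\label{eq:normal}
 T_PY_I=\{z_i=x_{i+1}\ \text{ for all }i\in\mathbb Z/r\}.
\end{equation}

The lines of $\QQ_i$ form a space $L_i\cong\PP^3$. The product
$\bL=\prod L_i$ is defined over $F$, and $\bL(F)$ is the set of lines of
$\QQ$. We call any $\ell=(\ell_i)\in\bL$ a line, and identify it with
$\prod\ell_i\subset\bQ$. The lines through $P_i$ form a line
$P_i^*\subset L_i$. As $P_i$ runs through $\ell_i$, the tangent
directions of the $P_i^*$ at $\ell_i$ run once through the directions of
a plane $\DD_i$. These planes form the standard contact distribution of
$\PP^3$; in particular no surface is everywhere tangent to them.

Explicitly, a tangent vector at the affine line $\{P_i+tv\}$ is a
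variation $J_0+tJ_1$, taken modulo $v$, with $J_1\perp v$. The plane
$\DD_i$ is given by $J_0\perp v$. A covector $\nu_i$ at $P_i$ vanishing
on $v$ defines the covector $\hat\nu_i(J)=\nu_i(J_0)$ on $L_i$, and
\begin{equation}\label{eq:contact}
 \DD_i\cap\ker\hat\nu_i=T_{\ell_i}P_i^*
 \qquad\text{if $\nu_i$ is not isotropic.}
\end{equation}

Let $\ell$ pass through a general point $P\in Y_I$, with directions
$(a_i^2,a_ib_i,b_i^2)$. By \eqref{eq:normal}, $\ell$ is \emph{tangent},
in the sense that $T_P\ell\cap T_PY_I\ne0$, exactly when
\begin{equation}\label{eq:tangent}
 \prod a_i=\pm\prod b_i .
\end{equation}
For a general solution of either sign, the intersection is spanned by a
vector $v$ with $y_i^2=x_ix_{i+1}\ne0$ for all $i$. Up to a scalar, the
only conormal vector of $Y_I$ vanishing on $\ell$ is then
\begin{equation}\label{eq:conormal}
 \nu=\sum_i\frac{dz_i-dx_{i+1}}{x_{i+1}(v)} .
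\end{equation}
None of its $r$ components $\nu_i$ is isotropic.

For a variety $Z$ mapping to $\bQ$, let $\Inc(Z)$ be the variety of pairs
$(P,\ell)\in Z\times\bL$ such that the image of $P$ lies on $\ell$. It is
a $(\PP^1)^h$-bundle over $Z$. By \eqref{eq:tangent}, the map
$\Inc(Y)\to\bL$ is dominant and generically finite for each component.

\begin{lemma}\label{lem:definable}
There are finitely many smooth projective geometrically irreducible
$F$-varieties $\widetilde Y$, each generically finite onto a component,
such that the union of the images of the sets $\widetilde Y(F)$ differs
from $\OO$ in $o(q^2)$ points. Every component occurs as an image.
\end{lemma}

\begin{proof}
Let $u$ be the indicator function of $\OO$, and fix a component $Y$. For
a general rational line $\ell$ and a rational point $P\in\ell\cap Y$,
\begin{equation}\label{eq:one}
 u(P)+\sum_{P'}u(P')=1,
\end{equation}
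where $P'\ne P$ runs over the rational points of $\ell$ on the
components. Let $W$ be a geometrically irreducible component, defined
over $F$ and dominating $\bL$, of the variety of triples $(P,P',\ell)$.
It dominates $Y$ and the component containing $P'$. At its generic point
$P_i\ne P_i'$ for one $i$, and so for every $i$ by Frobenius. A function
which is algebraic over both $F(P)$ and $F(P')$ is therefore an algebraic
function on $\bL$ whose differential vanishes on every $\DD_i$. Such a
function is constant. Hence Lemma~\ref{lem:mixing} applies to each $W$.

Take a common refinement of the resulting partitions of $Y(F)$, and let
$f$ be $u$ minus its averages on the parts. Multiply \eqref{eq:one} by
$f(P)$ and sum over $(P,\ell)$. We get
$\sum f^2=\sum fu=o(q^2)$. So $\OO\cap Y(F)$ differs negligibly from a
union of parts. Now apply \textup{(D)}, keep the components of the
\'etale cover which have rational points, and take smooth projective
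models.
\end{proof}

Let $\Omega$ be the set of geometric points of the varieties
$\widetilde Y$ whose images lie on the generic line. We call its elements
\emph{sheets}. The absolute Galois group of $F(\bL)$ acts on $\Omega$. A
\emph{Frobenius element} is one which induces Frobenius on $\overline F$.
By the Chebotarev theorem, that is, by \textup{(W)} applied to a twist of
the Galois closure, each Frobenius element gives the action of Frobenius
on the fibre over a large set of rational lines. The $o(q^2)$ exceptional
points in Lemma~\ref{lem:definable} lie on a negligible set of lines.
Consequently:

\begin{itemize}
\item[$(*)$] Every Frobenius element fixes a sheet, and all the sheets
which it fixes have the same image in $\bQ$.
\end{itemize}

Let $\II$ be the second fundamental form of $Y_I$ in the affine chart
$(\AAA^3)^r$.

\begin{proposition}\label{prop:nofold}
For general $P\in Y_I$, and $v,\nu$ as in \eqref{eq:conormal}, we have
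$\nu(\II(v,v))=0$.
\end{proposition}

\begin{proof}
Suppose not. Then there is a component $\mathcal R$ of the variety of
tangent pairs $(P,\ell)$, dominating $Y_I$, at whose general point
$Y_I\cap\ell$ has length exactly two at $P$. The projection
$(P,\ell)\mapsto\ell$ of the incidence variety of $Y_I$ is finite of
degree two near this point. So $\mathcal R$ maps onto a divisor in
$\prod_{i\in I}L_i$. Let $B$ be its preimage in $\bL$. The conormal of
$B$ at a general point $\ell$ has components $\hat\nu_i\ne0$ for
$i\in I$, and its other components vanish.

\emph{Step 1: the ramified points over $\ell$.} Let $\widetilde Y'$ be
any of the covers in Lemma~\ref{lem:definable}, and $Y'$ its image.
The map $\Inc(\widetilde Y')\to\bL$ is finite over $\ell$. Suppose that
it ramifies at a point over $\ell$ with image $P'\in Y'$. This is a
general point of a divisor $\mathcal R'$ dominating $B$, so the image of
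the differential there is $T_\ell B$. This image contains the tangent
lines of all the $P_i'^*$. By \eqref{eq:contact}, $P_i'=P_i$ for every
$i\in I$.

If $\mathcal R'$ did not dominate $\widetilde Y'$, it would be a union of
fibres of the bundle. Every line through $P$ would then lie in $B$, which
is false for general $P\in Y_I$. So $P'$ is general in $Y'$, the cover is
\'etale there, and $\ell$ is a general tangent line for some cycle $I'$
of $Y'$. Comparing the nonzero components of the conormal gives $I'=I$.
Hence $Y_I'=Y_I$, and $Y'=Y$ by Frobenius.

\emph{Step 2: the inertia element.} For each cycle $J$ of $Y$, let
$\Omega_J$ be the set of points of $Y_J$ on the generic line. Let $g$
generate an inertia group along $B$; it is trivial on $\overline F$.
It interchanges the two elements $\alpha,\beta\in\Omega_I$ which come
together along $\mathcal R$, and it is trivial on $\Omega_J$ for
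$J\ne I$. By Step~1, it moves a sheet if and only if that sheet lies over
$Y$ and its image in $\Omega_I$ is $\alpha$ or $\beta$.

\emph{Step 3: a Frobenius element without fixed sheets.} Choose a sheet
$\omega$ over $\alpha$. Since its cover is geometrically irreducible,
some Frobenius element $\phi$ fixes $\omega$. By $(*)$, the Frobenius
element $g\phi$ fixes a sheet $\omega'$. If $g$ fixed $\omega'$, so would
$\phi$. Then $(*)$ would put $\omega'$ over $\alpha$, where $g$ fixes no
sheet. Thus $g$ moves $\omega'$, and $\omega'$ lies over $\alpha$ or
$\beta$.

Put $m=h/r$. The element $\phi$ permutes the $m$ sets $\Omega_J$
cyclically, so $(g\phi)^m$ acts on $\Omega_I$ as $g\phi^m$. It must fix
$\alpha$ or $\beta$. But $\phi^m\alpha=\alpha$, so
$g\phi^m\alpha=\beta$, and $g\phi^m$ fixes neither. This is a
contradiction.
\end{proof}

We call a smooth hyperplane section of $\QQ_i$ a \emph{sphere}.

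\begin{corollary}\label{cor:sphere}
Let $P\in Y_I$ be general, let $i\in I$, and choose general lines
$\ell_j$ through $P_j$ for $j\in I\setminus\{i\}$. Near $P$, the set
\[
 \Sigma=\{P'\in Y_I:P_j'\in\ell_j\text{ for all }j\ne i\}
\]
projects isomorphically onto a piece of a sphere in $\QQ_i$. Its tangent
plane at $P_i$ is $x_i=\lambda z_i$, where
$\lambda=\prod_{j\ne i}(b_j/a_j)^2$.
\end{corollary}

\begin{proof}
By \eqref{eq:normal}, $\Sigma$ is a smooth surface at $P$, immersed in
$\QQ_i$ with the stated tangent plane. This plane contains two isotropic
directions. Let $\gamma\subset\Sigma$ be an integral curve of one of the
two direction fields, and put $v=\gamma'$. For $j\ne i$ the vector
$\gamma_j''$ is parallel to $\ell_j$. Therefore
\[
 \nu_i(\gamma_i'')=\nu(\gamma'')=\nu(\II(v,v))=0 .
\]
So $\gamma_i''$ is tangent to the surface. It is also orthogonal to the
isotropic vector $\gamma_i'$, hence proportional to it, and $\gamma_i$ is
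a line. The surface is thus doubly ruled. Since $\QQ_i$ contains no
plane, it is a smooth quadric surface.
\end{proof}

\section{Rigidity of the components}\label{sec:rigid}

\begin{theorem}\label{thm:trichotomy}
Each component $Y$ is of one of the following kinds.
\begin{enumerate}
\item[\textup{(E)}] $Y(F)$ is an elliptic quadric.
\item[\textup{(K)}] There are a Kantor ovoid $\OO'$ and a point
$V\in\OO'$ such that $Y(F)\subseteq\OO'\cup V^\perp$.
\item[\textup{(B)}] $r=2$. For each cycle $I=\{0,1\}$ there are planes
$\Pi_i$ meeting $\QQ_i$ in smooth conics, and a projectivity
$\Pi_0\to\Pi_1$ matching the conics. The variety $Y_I$ is the closure of
the set of pairs for which $P_0^\perp\cap\Pi_0$ and $P_1^\perp\cap\Pi_1$
are corresponding secant lines.
\end{enumerate}
In each case $\Inc(Y)\to\bL$ is birational.
\end{theorem}

\begin{proof}
If $r=1$, the factors of $Y$ are conjugate spheres by
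Corollary~\ref{cor:sphere}. So $Y(F)$ is a smooth hyperplane section of
$\QQ$, which is elliptic by Proposition~\ref{prop:algebraic}. A general
line meets $Y$ once. Assume from now on that $r\ge2$. We work in an
analytic neighbourhood of a general point of $Y_I$.

\emph{Step 1: a foliation by products of conics.} By \eqref{eq:normal},
the tangent vectors of $Y_I$ supported on the $i$-th factor form a line,
spanned by the vector $e_i$ in the $y_i$-direction. An integral curve of
this line field moves only $P_i$, so it lies on every surface $\Sigma$ of
Corollary~\ref{cor:sphere}. Since $\lambda$ varies, it lies on two
distinct spheres. As $e_i$ is not isotropic, it is part of a smooth conic
$C_i\subset\QQ_i$. The line $C_i^\perp$ meets $\QQ_i$ in two
non-collinear points $A_i,B_i$. The conormals of $A_i^\perp$ and
$B_i^\perp$ at $P_i$ are the two isotropic directions annihilating $e_i$.
We label the points so that these are $dx_i$ and $dz_i$, respectively.

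Put $\II_i=(dz_i-dx_{i+1})\circ\II$, a quadratic form in the $x_j$ and
$y_j$. Proposition~\ref{prop:nofold} says that
\[
 \sum_i\frac{\II_i(x,y)}{x_{i+1}}=0
 \qquad\text{whenever }y_j^2=x_jx_{j+1}\ne0\text{ for all }j .
\]
The signs of the $y_j$ are arbitrary. For $j\ne k$, the terms in $y_jy_k$
therefore sum to zero by themselves. The functions $1/x_{i+1}$ are
linearly independent, so $\II(e_j,e_k)=0$. This means that the derivative
of $e_j$ along $e_k$ is tangent to $Y_I$. It is supported on the $j$-th
factor, so it is a multiple of $e_j$. Hence the $e_j$ span an integrable
distribution, whose leaves are open subsets of products $\prod C_j$. The
points $A_j,B_j$ are functions on the local leaf space, which has
dimension $r$.

\emph{Step 2: the points $A_j$ and $B_j$ move on curves.} Choose local
vector representatives. Differentiating $\langle A_j,P_j\rangle=0$ shows
that $\langle dA_j,P_j\rangle$ is a nonzero multiple of the restriction
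of $dx_j$ to $Y_I$. In the same way $\langle dB_{j-1},P_{j-1}\rangle$ is
a nonzero multiple of $dz_{j-1}=dx_j$. On a leaf, $P_{j-1}$ and $P_j$
vary independently. So the common direction of these two covectors
depends only on the leaf.

The points of $C_j$ span $A_j^\perp/A_j$, and similarly for $B_{j-1}$.
It follows that the maps $A_j$ and $B_{j-1}$ have rank one and the same
kernel. Thus there are local coordinates $t_j$ on the leaf space with
\[
 A_j=A_j(t_j),\qquad B_j=B_j(t_{j+1}).
\]
Let $g_j$ be the local isomorphism of curves
$B_j(t)\mapsto A_{j+1}(t)$.

\emph{Step 3: the two curves are coplanar.} The sphere of
Corollary~\ref{cor:sphere} contains the conics $C_i$ through the points
of $\Sigma$. These form a one-parameter family, along which both $t_i$
and $t_{i+1}$ have nonzero derivative. All the lines $A_iB_i$ in this
family pass through the pole $c_i\notin\QQ_i$ of the sphere. Hence the
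tangent lines of the two curves at $A_i$ and $B_i$ are coplanar. This
holds for general $(t_i,t_{i+1})$, so the lines $A_iB_i$ sweep out only a
surface. They form a two-parameter family, and the surface is a plane
$\Pi_i$.

These planes are determined by $Y$, so Frobenius permutes them. Since
$A_i$ and $B_i$ are not collinear, there are two possibilities, the same
for all $i$. Either $\Pi_i\cap\QQ_i$ is a pair of lines, one carrying
$A_i$ and the other $B_i$, or it is a smooth conic carrying both.

\emph{Step 4: the maps $g_j$.} Take $i=0$ in
Corollary~\ref{cor:sphere}. For $j\ne0$ put
$c_j=\ell_j^\perp\cap\Pi_j$; this is a general point of the line
$A_jB_j=P_j^\perp\cap\Pi_j$. Along $\Sigma$, the line $A_jB_j$ passes
through $c_j$ for every $j$, including $j=0$. Let
$\iota_j\colon A_j\mapsto B_j$ be the perspectivity with centre $c_j$.
Going once around the cycle, we obtain
\begin{equation}\label{eq:cycle}
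 g_{r-1}\,\iota_{r-1}\cdots g_1\,\iota_1\,g_0=\iota_0^{-1}.
\end{equation}
With $P$ fixed, the derivatives $\iota_1',\ldots,\iota_{r-1}'$ at the
base points take arbitrary general values as the $\ell_j$ vary.

Suppose that $\Pi_j\cap\QQ_j$ is a pair of lines meeting at $V_j$. Use
affine parameters on them, with $V_j$ at infinity. The perspectivities
are then affine maps. Apply the operator $g\mapsto g''/g'$ to
\eqref{eq:cycle}. The chain rule gives
\[
 \sum_{j=0}^{r-1}k_j\,\frac{g_j''}{g_j'}\,\iota_1'\cdots\iota_j'=0,
\]
with nonzero $k_j$ depending only on $P$. Hence every $g_j$ is affine.
The $V_j$ define a rational point $V$. In the affine chart complementary
to $V^\perp$, the sections $A_j^\perp$ and $B_j^\perp$ form two families
of parallel planes. Thus $Y$ is an affine subspace in this chart, and a
general line meets it once. It coincides with its tangent spaces, so
Proposition~\ref{prop:algebraic} and \textup{(T)} give \textup{(K)}.

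Suppose instead that $\Pi_j\cap\QQ_j$ is a smooth conic. The
perspectivities are now its involutions. The same argument, with the
Schwarzian derivative and the squares of the $\iota_j'$, shows that every
$g_j$ is a projectivity. Letting $P$ vary as well, we see that the left
side of \eqref{eq:cycle} has trace zero for all involutions
$\iota_1,\ldots,\iota_{r-1}$. Products of two involutions are dense in
$\mathrm{PGL}_2$, so $r=2$. Then $g_0g_1\iota$ has trace zero whenever
$\iota$ has, so $g_0g_1$ is the identity. Extending $g_0$ to the planes
gives \textup{(B)}. A general line $(\ell_0,\ell_1)$ meets $Y_I$ once,
because exactly one line of $\Pi_0$ passes through
$\ell_0^\perp\cap\Pi_0$ and the point corresponding to
$\ell_1^\perp\cap\Pi_1$.
\end{proof}

\section{Proof of the main result}\label{sec:proof}

\begin{lemma}\label{lem:one}
The ovoid $\OO$ has only one component.
\end{lemma}

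\begin{proof}
Suppose that $Y\ne Y'$ are components, with covers
$\widetilde Y,\widetilde Y'$ from Lemma~\ref{lem:definable}. By
Theorem~\ref{thm:trichotomy}, intersection defines rational maps
$\ell\mapsto P(\ell)\in Y$ and $\ell\mapsto P'(\ell)\in Y'$. They make
$\overline F(\bL)$ a purely transcendental extension of both
$\overline F(Y)$ and $\overline F(Y')$. Let $M$ be the intersection of
the Galois closures of $\Inc(\widetilde Y)$ and $\Inc(\widetilde Y')$
over $\overline F(\bL)$. Birationally, $M$ is the pullback of a cover of
$Y$, and also of a cover of $Y'$. We show that it is trivial.

Fix $i$ and general lines $\ell_j$ for $j\ne i$. By
Corollary~\ref{cor:sphere}, there are spheres
$\sigma,\sigma'\subset\QQ_i$ with $P_i(\ell)=\ell_i\cap\sigma$ and
$P_i'(\ell)=\ell_i\cap\sigma'$. They are distinct, since otherwise
Frobenius would give $P(\ell)=P'(\ell)$. On this copy of $L_i$, the point
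$P(\ell)$ depends only on $P_i(\ell)$, and likewise for $P'$. So each
component of the restriction of $M$ to $L_i$ is pulled back both from
$\sigma$ and from $\sigma'$.

Suppose that the cover of $\sigma$ ramifies along a curve $\Gamma$. Its
pullback ramifies along the surface $\bigcup_{P_i\in\Gamma}P_i^*$. This
surface must then also be ruled by lines $P_i'^*$ with
$P_i'\in\sigma'$. It is not everywhere tangent to $\DD_i$, so the two
rulings coincide, and $\Gamma\subset\sigma'$. The cover is therefore
unramified over $\sigma\setminus\sigma'$. This is a smooth affine quadric
or an affine plane, and is simply connected. Thus $M$ is trivial over a
general copy of each $L_i$. It has no branch divisor in $\bL$, and so it
is trivial.

The two Galois closures are consequently linearly disjoint. Some
Frobenius element therefore fixes a sheet of $\widetilde Y$ and a sheet
of $\widetilde Y'$, contrary to $(*)$.
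\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose that there are counterexamples for infinitely many $p$. Choose
the ultrafilter to contain this set of primes, and let $\OO$ be the
ultraproduct of the counterexamples. Let $Y$ be its unique component.
Then $S\subseteq Y(F)$, and almost all points of $Y(F)$ lie in $\OO$ by
\textup{(W)}.

Suppose that $Y$ is of kind \textup{(B)}. At a general point, $Y_I$ has
exactly two conormal directions with both components isotropic, namely
$dz_0-dx_1$ and $dz_1-dx_0$. Choosing one of them amounts to choosing one
of the two points in which $P_0^\perp\cap\Pi_0$ meets the conic. This
defines a geometrically irreducible double cover of $Y_I$. The product of
these covers over all cycles is defined over $F$. By \textup{(W)}, a
large set of points of $Y(F)$ lifts to rational points of it.

However, at almost all points of $Y(F)$ the tangent space has the form
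\eqref{eq:kantor}, by Proposition~\ref{prop:algebraic} and \textup{(T)}.
There Frobenius permutes the $h$ conormals
$dz_i-\vartheta^{p^i}dx_{i+s}$ cyclically, so no selection of half of
them is rational. This excludes \textup{(B)}.

A hyperplane $V^\perp$ contains at most $q+1$ points of $\OO$. In cases
\textup{(E)} and \textup{(K)}, there is therefore an elliptic quadric or
Kantor ovoid $\OO'$ with $|\OO\setminus\OO'|\le q+2$. By assumption
$\OO\ne\OO'$. Each point of $\OO\setminus\OO'$ is collinear with $q+1$
points of $\OO'\setminus\OO$, and conversely. These two sets thus have
$q+1$ or $q+2$ points, and any three points of $\OO\setminus\OO'$ are
collinear with at least $q-1$ common points of $\OO'$. The three points
span a plane, and the common points lie on its polar line. That line is
then contained in $\QQ$ and meets $\OO'$ more than once, a contradiction.
\end{proof}

\section{Concluding remarks and open problems}\label{sec:open}

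Theorem~\ref{thm:main} says nothing when $p$ is fixed and $h$ grows. It
remains to find an explicit $p_0(h)$, and to decide whether $p\ge5$
suffices for every $h$. A bound independent of $h$ would in particular
remove the dependence on $h$ from \textup{(T)}.

A second problem concerns $Q(6,q)$. An ovoid of this quadric induces an
ovoid of $Q(4,q)$ at every point outside it. For prime $q>3$ this leads
to nonexistence \cite{BGS}. For $p\ge p_0(h)$, Theorem~\ref{thm:main}
leaves only the Kantor ovoids as further possibilities for the induced
ovoids. Can they be excluded?

Finally, Theorem~\ref{thm:local} does not use the quadric. It may be
applied to any set of $q^2$ points of $\AG(3,q)$ with at least $q$
non-determined directions. Determining the varieties which occur there
would be a first step towards the correct form of the weak cylinder
conjecture over $\mathbb F_{p^h}$.

\end{document}
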